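\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Tt}{\mathcal{H}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Mm}{\mathbf{M}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Alb}{\operatorname{Alb}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Set-up}

\begin{document}

\title{On global ACC and the global index conjecture for foliations}
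\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the global ACC for lc foliated triples of any dimension and rank, and we reduce Shokurov's global index conjecture for such triples to the classical index conjecture for slc pairs. Combined with the recent solution of the latter, this shows that $I(K_\Ff+B)\sim 0$ for every $d$-dimensional lc foliated log Calabi-Yau triple $(X,\Ff,B)$ with coefficients in a rational DCC set $\Gamma$, where $I$ depends only on $d$ and $\Gamma$.

For purely transcendental foliations the classical conjecture is not needed, and for $d\geq2$ we find the optimal value $I=\operatorname{lcm}\{m\mid\varphi(m)\leq 2d\}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties in this paper are complex.

Log Calabi-Yau pairs of fixed dimension with coefficients in a DCC set have only finitely many possible coefficients. Shokurov conjectured that in the rational case their index is bounded as well. Liu, Luo, and Meng \cite[Theorem 1.1]{LLM23} proved the first statement for lc foliated triples $(X,\Ff,B)$ of dimension at most $3$ with rational coefficients, and the second one when moreover $B\neq0$. They predicted that the index is bounded in every dimension, also when $B=0$. Their arguments use resolution of singularities and the minimal model program for foliations in dimension at most $3$.

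\medskip

\noindent\textbf{Global ACC and the global index conjecture}. Our main result removes the restrictions on the dimension and on the boundary.

\begin{thm}\label{thm: main}
For every positive integer $d$ and every DCC set $\Gamma\subset[0,1]\cap\Qq$ there is a positive integer $I=I(d,\Gamma)$ with the following property. If $(X,\Ff,B)$ is a projective lc foliated triple of dimension $d$ with $B\in\Gamma$ and $K_\Ff+B\equiv0$, then
\begin{enumerate}
\item $IB$ is integral, and
\item $I(K_\Ff+B)\sim0$.
\end{enumerate}
\end{thm}

For $\Ff=T_X$, part (2) is the classical index conjecture. We do not reprove it. We use it as an input, in the following form.

\begin{quote}
$(\Ind_k)$ For each finite set $\Phi\subset[0,1]\cap\Qq$ there is a positive integer $I$ such that $I(K_V+\Delta)$ is Cartier and linearly trivial for every connected projective slc pair $(V,\Delta)$ with $\dim V\leq k$, $\Delta\in\Phi$, and $K_V+\Delta\sim_\Qq0$.
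\end{quote}

This is known for $k\leq3$ \cite{Xu19,JL21}. For all $k$ it is the main theorem of the recent preprint \cite{OAI26}, so Theorem \ref{thm: main}(2) in full generality depends on that preprint. No other result of this paper does. The next theorem makes the dependence precise. The \emph{algebraic rank} of $\Ff$ is the rank of its largest algebraically integrable subfoliation.

\begin{thm}\label{thm: precise}
Let $\Gamma\subset[0,1]$ be a DCC set. Let $(X,\Ff,B)$ be a projective lc foliated triple of dimension $d$ and algebraic rank $a$, with $B\in\Gamma$ and $K_\Ff+B\equiv0$.
\begin{enumerate}
\item The coefficients of $B$ lie in a finite set which depends only on $a$ and $\Gamma$.
\item If $\Gamma\subset\Qq$ and $(\Ind_k)$ holds for $k=\min\{a+1,d\}$, then $I(K_\Ff+B)\sim0$ for a positive integer $I$ which depends only on $d$ and $\Gamma$.
\end{enumerate}
\end{thm}

In particular, \cite{OAI26} is not needed for foliations of algebraic rank at most $2$ in any dimension. The closest earlier results are as follows.

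\begin{enumerate}
\item In dimension $2$, see \cite{Che22} for the global ACC and \cite{Per05,LLM23} for the index. In dimension $3$, the global ACC of \cite{LLM23} was extended to real coefficients in \cite{LMX23}. We also recall an announcement of the three-dimensional index theorem by J.~Liu and S.~Qin, which we have not been able to consult.
\item For $\Ff=T_X$ the global ACC is \cite[Theorem 1.5]{HMX14}. For algebraically integrable foliations it is proved in \cite{CHLX23}.
\item When $K_\Ff\equiv0$, the divisor $K_\Ff$ is torsion for canonical foliations of co-rank one on klt varieties \cite{LPT18,Dru21,DO22}. The same holds for regular foliations which have rank two or a numerically flat tangent bundle \cite{DPPT24}.
\end{enumerate}

\medskip

\noindent\textbf{Purely transcendental foliations}. The main work concerns foliations of algebraic rank $0$, where we obtain the best possible constant. With $\varphi$ denoting Euler's function, put
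$$I_n:=\operatorname{lcm}\{m\geq1\mid\varphi(m)\leq2n\}.$$
Thus $I_2=120$ and $I_3=2520$.

\begin{thm}\label{thm: transcendental}
Let $(X,\Ff,B)$ be a projective lc foliated triple of dimension $d$ such that $\Ff$ is purely transcendental and $K_\Ff+B\equiv0$. Then $B=0$ and $I_dK_\Ff\sim0$. For $d\geq2$, no smaller positive integer has this property for all such triples.
\end{thm}

\noindent\textit{Idea of the proof}. Let $\Gg$ be the algebraic part of $\Ff$, so that $\Ff$ is the pullback of a purely transcendental foliation $\Tt$ on the space of leaves of $\Gg$. As in \cite{LLM23}, the starting point is the theorem of Campana-P\u{a}un \cite{CP19}. It lets us write $K_\Ff+B$ as the sum of two pseudo-effective classes, $K_\Gg+B$ and the pullback of $K_\Tt$. Both must vanish, and the global ACC follows. To bound the index there are four further steps.
\begin{enumerate}
\item We bound the index of $K_\Gg+B$ by restricting to minimal lc centers, as in \cite{FG14}. The link between slc indices and pluricanonical representations used here goes back to \cite{Fuj00,Xu19}.
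\item We find a klt model on which $K_\Tt\equiv0$. This needs the minimal model program only for pairs and for algebraically integrable foliations.
\item We show that $\Tt$ is numerically flat after a quasi-\'etale cover. The dichotomy between algebraicity and flatness comes from \cite{Dru18,HP19}. Here we need no stability assumption: we use a differentiation argument in the spirit of \cite{EKL95} to show that ample divisors separate very high jets along transcendental leaves.
\item We filter $\Tt$ by pieces which occur in rational local systems of rank at most $2d$. This gives the constant $I_d$. For the use of Shafarevich maps and Hodge theory for flat foliations, compare \cite{DPPT24}.
\end{enumerate}

\noindent\textit{Structure of the paper}. Section \ref{sec: prelim} collects notation and known results, and Section \ref{sec: klt} constructs klt models. Section \ref{sec: acc} proves the global ACC. Sections \ref{sec: algebraic}--\ref{sec: index flat} carry out the four steps above. The proofs of the main theorems are completed in Section \ref{sec: proof}.

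\section{Preliminaries}\label{sec: prelim}

We use the notation of \cite{KM98} for pairs and that of \cite{LLM23} for foliations.

\subsection{Foliations}

A \emph{foliated triple} $(X,\Ff,B)$ consists of a normal variety, a foliation, and an $\Rr$-divisor $B\geq0$ such that $K_\Ff+B$ is $\Rr$-Cartier. For a prime divisor $E$ over $X$, put $\epsilon(E)=0$ if $E$ is $\Ff$-invariant and $\epsilon(E)=1$ otherwise. The triple is \emph{lc} if $a(E,\Ff,B)\geq-\epsilon(E)$ for all $E$. It is \emph{canonical} if $a(E,\Ff,B)\geq0$ for all exceptional $E$. For a reduced divisor $E$, we write $E^\Ff$ for the sum of its non-invariant components.

A \emph{generalized foliated quadruple} (\emph{gfq}) $(X,\Ff,B,\Mm)$ has in addition a nef $\mathbf b$-divisor $\Mm$ \cite{LLM23,CHLX23}. These appear only in Section \ref{sec: leaves}.

A foliation is \emph{purely transcendental} if no algebraic curve through a very general point is tangent to it. Every foliation $\Ff$ is the pullback of a purely transcendental foliation $\Tt$ under a dominant map $X\dashrightarrow Z$ with connected general fibers \cite[Lemma 2.4]{LPT18}. The foliation $\Gg$ induced by this map is the \emph{algebraic part} of $\Ff$. The variety $Z$, defined up to birational equivalence, is the \emph{space of leaves} of $\Gg$. A prime divisor over $X$ is \emph{horizontal} if it dominates $Z$. The horizontal divisors are exactly those which are not $\Gg$-invariant, and they are not $\Ff$-invariant.

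An \emph{equidimensional model} consists of a projective birational morphism $g\colon W\to X$ and an equidimensional contraction $p\colon W\to Z$ inducing $\Gg_W:=g^{-1}\Gg$, such that
\begin{itemize}
\item $Z$ is smooth and $W$ is $\Qq$-factorial klt, and
\item the exceptional divisors and $g_*^{-1}B$ lie in a toroidal boundary of $W$.
\end{itemize}
Such models exist and can be chosen to dominate given models of $X$ and $Z$ \cite[Definition-Theorem 6.5]{LLM23}. By \cite[2.9]{Dru17},
\begin{equation}\label{eq: ram}
K_{g^{-1}\Ff}\sim K_{\Gg_W}+p^*K_\Tt+R,\qquad R\geq0.
\end{equation}

\begin{thm}[{\cite[Theorem 3.4]{CP19}, \cite[Proposition 4.1]{Dru17}}]\label{thm: psef}
Let $p\colon W\to Z$ be as above, with $W$ projective. Let $\Delta\geq0$ be a $\Qq$-divisor such that $(W,\Delta)$ is lc over the generic point of $Z$. If $K_W+\Delta$ is pseudo-effective on a general fiber, then $K_{\Gg_W}+\Delta$ is pseudo-effective.
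\end{thm}

\begin{lem}\label{lem: semistable}
Let $\Tt$ be a purely transcendental foliation on a $\Qq$-factorial projective variety. Then every subsheaf of $\Tt$ has non-positive degree on every movable class. In particular, $K_\Tt$ is pseudo-effective.
\end{lem}
\begin{proof}
Otherwise, on a resolution, the maximal destabilizing subsheaf of $\Tt$ has positive slope. It is then an algebraically integrable foliation by \cite[Theorem 1.1]{CP19}; see \cite[Section 3]{LLM23}.
\end{proof}

\subsection{Numerically flat bundles}\label{sec: nf}

A vector bundle is \emph{numerically flat} if it is nef and $c_1\equiv0$. On a smooth projective variety, such a bundle $\Ee$ has the following properties \cite[Section 1]{DPS94}.
\begin{itemize}
\item It is an iterated extension of unitary flat bundles, and its duals and tensor powers are numerically flat.
\item A nonzero section of $\Ee$ has no zeros.
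\item For every subsheaf $\Ee'$, the class $-c_1(\Ee')$ is pseudo-effective. If $\Ee'$ is saturated and $c_1(\Ee')\equiv0$, then $\Ee'$ is a numerically flat subbundle.
\end{itemize}

Local vector fields on a variety lift to its normalization (Seidenberg) and to its functorial resolution \cite[Corollary 4.7]{GKK10}. We combine this with the following remark.

\begin{lem}\label{lem: saturated}
Let $\Ee$ be a vector bundle with $c_1\equiv0$ on a smooth projective variety $W$. Let $\Ee\to T_W$ be a morphism which is generically an isomorphism onto a purely transcendental foliation $\Tt$. Then $\Ee=\Tt$.
\end{lem}
\begin{proof}
The determinant of $\Ee\to\Tt$ vanishes on a divisor $D\geq0$ with $K_\Tt\equiv-D$. Lemma \ref{lem: semistable} gives $D=0$, and both sheaves are reflexive.
\end{proof}

\section{Klt models}\label{sec: klt}

The following lemma replaces foliated dlt modifications.

\begin{lem}\label{lem: klt model}
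Let $X$ be a normal projective variety. There is a projective birational morphism $h\colon X'\to X$, with $X'$ $\Qq$-factorial klt and reduced exceptional divisor $E$, with the following property. Let $\Ff$ be a foliation on $X'$, and let $B'\geq0$ be an $\Rr$-divisor with no exceptional components. If
$$K_\Ff+E^\Ff+B'\equiv_XD$$
for an $h$-exceptional $\Rr$-divisor $D\geq0$, then $D=0$.
\end{lem}
\begin{proof}
Take a log resolution with its reduced exceptional divisor as boundary, and run an MMP over $X$ with scaling of an ample divisor. After finitely many steps we reach a $\Qq$-factorial dlt pair $(X',E)$ such that $K_{X'}+E$ is a limit of classes which are movable over $X$ \cite[Theorem 2.3]{Fuj11}.

Suppose that $D\neq0$. Put $n=\dim X$, and let $c$ be the largest dimension of the image in $X$ of a component of $D$. Let $A$ and $H$ be very ample on $X$ and $X'$ respectively. Cutting down to a surface gives $D^2\cdot(h^*A)^c\cdot H^{n-c-2}<0$. So there is a component $S$ of $D$ with $\dim h(S)=c$ such that $D|_T\cdot H^{n-c-2}<0$, where $T$ is a component of a very general fiber of $S\to h(S)$. Since $B'|_T\geq0$, it is enough to show that
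\begin{equation}\label{eq: degree}
(K_\Ff+E^\Ff)|_T\cdot H^{n-c-2}\geq0.
\end{equation}

By adjunction, $(K_{X'}+E)|_T=K_T+\Delta_T$ for a dlt pair $(T,\Delta_T)$. This class is pseudo-effective by the choice of $X'$.

We may discard subsets of $X'$ of codimension at least $3$, because they meet $T$ in codimension at least $2$. Near $S$, the pair $(X',E)$ is then locally the quotient of a log smooth pair by a cyclic group acting freely in codimension one. The orbifold structure induced on $S$ is the one given by the different \cite[Section 3.3]{Kol13}. We work on this orbifold.

The bundle $\Omega_{X'}(\log E)|_T$ is an iterated extension of the orbifold cotangent bundle of $(T,\Delta_T)$ and of trivial bundles. The trivial pieces come from the residue along $S$ and from forms on $h(S)$. Since $K_T+\Delta_T$ is pseudo-effective, every quotient of the orbifold cotangent bundle on an adapted cover has non-negative degree; apply \cite[Theorem 1.3]{CP19} to a log resolution of $(T,\Delta_T)$. The same therefore holds for $\Omega_{X'}(\log E)|_T$.

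The sheaf $\Ff_{\log}:=\Ff\cap T_{X'}(-\log E)$ is saturated in $T_{X'}(-\log E)$ and has determinant $-(K_\Ff+E^\Ff)$. It is locally free outside codimension $3$, and it is a subbundle at the generic point of $S$. So $\Omega_{X'}(\log E)|_T\to\Ff_{\log}^*|_T$ is generically surjective. This proves \eqref{eq: degree}.
\end{proof}

\begin{cor}\label{cor: klt model}
Let $(X,\Ff,B)$ be a projective lc foliated triple, let $h$ be as in Lemma \ref{lem: klt model}, and put $\Ff'=h^{-1}\Ff$. Then $K_{\Ff'}+h_*^{-1}B+E^{\Ff'}=h^*(K_\Ff+B)$.
\end{cor}
\begin{proof}
The difference of the two sides is exceptional, and it is effective because the triple is lc.
\end{proof}

\section{The algebraic part and proof of Theorem \ref{thm: precise}(1)}\label{sec: acc}

\begin{setup}\label{setup}
$(X,\Ff,B)$ is a projective lc foliated triple with $K_\Ff+B\equiv0$, and $X$ is $\Qq$-factorial klt. The foliation $\Gg$ is the algebraic part of $\Ff$. The morphisms $g\colon W\to X$ and $p\colon W\to Z$ form an equidimensional model, and $\Tt$ is the purely transcendental foliation on $Z$.
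\end{setup}

\begin{prop}\label{prop: split}
In Set-up \ref{setup}:
\begin{enumerate}
\item $(X,\Gg,B)$ is lc and $K_\Gg+B\equiv0$.
\item $K_\Tt\equiv N$ for a $\Qq$-divisor $N\geq0$ such that $p^*N$ is $g$-exceptional.
\item $K_\Ff\sim K_\Gg+g_*p^*K_\Tt$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $B=B^h+B^v$ with $B^h$ horizontal and $B^v$ vertical. Let $\Delta$ be the sum of $g_*^{-1}B^h$ and the horizontal exceptional divisors.

Since $(X,\Ff,B)$ is lc and $K_\Ff+B\equiv0$, the restriction of $K_W+\Delta$ to a general fiber of $p$ is numerically equivalent to an effective divisor. Approximate the coefficients of $\Delta$ from above by rational numbers. Theorem \ref{thm: psef} then shows that $K_{\Gg_W}+\Delta$ is pseudo-effective. By \eqref{eq: ram},
$$0\equiv K_\Ff+B\sim(K_\Gg+B^h)+g_*p^*K_\Tt+(g_*R+B^v).$$
By Lemma \ref{lem: semistable} all three summands are pseudo-effective, so each is numerically trivial. Hence $g_*R=B^v=0$. This gives (3) and $K_\Gg+B\equiv0$.

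A pseudo-effective exceptional divisor is effective \cite[Chapter III]{Nak04}. Thus
$$K_{\Gg_W}+\Delta-g^*(K_\Gg+B)\geq0.$$
Since $W$ can be chosen to contain any given divisor over $X$, we get (1).

In the same way, $p^*K_\Tt-g^*g_*p^*K_\Tt$ is effective and exceptional. It is numerically trivial over $Z$, and $p$ is equidimensional with connected fibers, so it equals $p^*N$ for some $N\geq0$. This proves (2).
\end{proof}

We use the following consequence of \cite[Theorem 3.10 and Proposition 3.6]{ACSS21}; see also \cite{CHLX23}.

\begin{thm}\label{thm: acss}
A projective lc algebraically integrable triple has a $\Qq$-factorial crepant model $(X,\Gg,B)$, in which every new component of $B$ has coefficient $1$, with the following properties. The foliation $\Gg$ is induced by an equidimensional contraction $f\colon X\to Z$ onto a smooth variety. There is an snc divisor $\Sigma_Z$ such that, for every reduced snc divisor $\Sigma\geq\Sigma_Z$, the pair $(X,B+f^{-1}(\Sigma))$ is lc and
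$$K_\Gg\sim K_X+f^{-1}(\Sigma)-f^*(K_Z+\Sigma).$$
Here $f^{-1}(\Sigma)$ is the reduced preimage.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm: precise}(1)]
Add $1$ to $\Gamma$. By Corollary \ref{cor: klt model} we may assume that we are in Set-up \ref{setup}. By Proposition \ref{prop: split}(1), all components of $B$ are horizontal and Theorem \ref{thm: acss} applies to $(X,\Gg,B)$. A general fiber of the resulting contraction is an $a$-dimensional lc pair with numerically trivial log canonical divisor. Its coefficients lie in $\Gamma$ and include all coefficients of $B$. We conclude by \cite[Theorem 1.5]{HMX14}.
\end{proof}

\section{Index theorem for algebraically integrable foliations}\label{sec: algebraic}

\begin{lem}\label{lem: brep}
Assume $(\Ind_{k+1})$, and let $m$ be a positive even integer. There is a positive integer $e=e(k,m)$ with the following property. Let $(F,\Delta)$ be a projective klt pair with $\dim F\leq k$ and $m(K_F+\Delta)\sim0$, trivialized by a form $\omega$. If $\psi$ is a birational self-map of $F$ with $\psi^*\omega=c\omega$ for a root of unity $c$, then $c^e=1$.
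\end{lem}
\begin{proof}
We may assume that $\dim F>0$. After passing to a $\Qq$-factorial terminalization of $(F,\Delta)$, the map $\psi$ is an isomorphism in codimension one. Choose an ample Cartier divisor $A$ such that $A':=\psi^*A$ is Cartier. The ring
$$R:=\bigoplus_{i,j\geq0}H^0(F,iA+jA')$$
is finitely generated \cite[Corollary 1.1.9]{BCHM10}. Grade it by $i+j$ and put $V'=\operatorname{Proj}R$. This normal variety is a birational contraction of $P=\mathbb P(\Oo(A)\oplus\Oo(A'))$.

Both $\bigoplus_iH^0(iA)$ and $\bigoplus_jH^0(jA')\cong\bigoplus_jH^0(jA)$ are quotients of $R$. They define disjoint divisors $F_0,F_\infty\subset V'$, each identified with $F$. These are the strict transforms of the two natural sections of $P$.

Let $t$ be a fiber coordinate on $P$. The form $\Omega=\omega\otimes(dt/t)^m$ trivializes $m$ times the log canonical divisor of an lc pair on $P$. Hence it does the same for an lc pair $(V',\Delta'+F_0+F_\infty)$. Its residues along $F_0$ and $F_\infty$ are $\omega$ and $c^{\pm1}\omega$. In particular, both differents equal $\Delta$.

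Let $V$ be the Proj of the subring of elements of $R$ whose two restrictions to $F$ agree. It is obtained from $V'$ by gluing $F_0$ to $F_\infty$. The sequence
$$0\to\Oo_V\to\Oo_{V'}\to\Oo_F\to0$$
shows that $V$ is $S_2$, and $V$ is nodal in codimension one. Let $\Delta_V$ be the image of $\Delta'$. A local section of $jm(K_{V'}+\Delta'+F_0+F_\infty)$ descends to $V$ exactly when its two residues agree \cite[Proposition 5.8]{Kol13}. Locally on $V$, we can arrange this for $\Omega$ by multiplying it by a unit.

Thus $(V,\Delta_V)$ is slc, $m(K_V+\Delta_V)$ is Cartier, and $jm(K_V+\Delta_V)\sim0$ if and only if $c^j=1$. Since $m\Delta_V$ is integral, $(\Ind_{k+1})$ gives $e$.
\end{proof}

\begin{prop}\label{prop: algebraic}
Let $\Phi\subset[0,1]\cap\Qq$ be a finite set. Let $(X,\Gg,B)$ be a projective lc algebraically integrable triple of dimension $d$ and rank $a$, with $B\in\Phi$ and $K_\Gg+B\equiv0$. If $(\Ind_k)$ holds for $k=\min\{a+1,d\}$, then $I(K_\Gg+B)\sim0$ for a positive integer $I$ depending only on $d$ and $\Phi$.
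\end{prop}
\begin{proof}
For lc pairs, a numerically trivial log canonical divisor is torsion \cite{Gon13}. So we may assume that $0<a<d$. Add $1$ to $\Phi$, pass to the model $f\colon X\to Z$ of Theorem \ref{thm: acss}, and put $L=K_\Gg+B$.

\smallskip\noindent\textbf{Step 1}. We reduce to the case where $Z$ is a curve.

By $(\Ind_a)$ there is an even integer $m=m(a,\Phi)$ such that $m\Phi\subset\mathbb Z$ and $mL$ is trivial on the generic fiber. Since $L\equiv0$ and $f$ is equidimensional, $mL\sim f^*D$ for a $\Qq$-divisor $D\equiv0$.

A general complete intersection curve $C\subset Z$ meets all components of $D$ transversally, and $\pi_1(C)\to\pi_1(Z)$ is surjective. So for any integer $e$, we have $eD\sim0$ if and only if $eD|_C\sim0$. By adjunction, the properties of $\Sigma_Z$ in Theorem \ref{thm: acss} pass to $f^{-1}(C)\to C$. We may therefore assume that $Z=C$.

\smallskip\noindent\textbf{Step 2}. We trivialize $mL$ after a base change.

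Choose a finite Galois cover $C'\to C$ such that the normalized base change $X'$ has reduced fibers. Then $L$ pulls back to $K_{X'/C'}+B'$, and $(X',B'+X'_c)$ is lc for every $c\in C'$. These properties persist under further base change.

Let $(X'',B'')$ be a dlt modification of $(X',B')$. Let $S$ be a minimal lc center of it, with $S=X''$ in the klt case. Then $S$ dominates $C'$. Adjunction gives a klt pair $(S,B_S)$ such that $K_{S/C'}+B_S\equiv0$ and $(S,B_S+S_c)$ is lc for all $c$. After enlarging $C'$ we may assume that $S\to C'$ has connected fibers. This fibration has zero discriminant and numerically trivial moduli part, so it is isotrivial by \cite[Theorem 3.3]{Amb05}. Enlarging $C'$ again, we may assume that its generic fiber is $(F,\Delta)\times_\Cc K'$, where $K'=\Cc(C')$ and $(F,\Delta)$ is klt. From now on we use the dlt property only on the generic fiber.

Since $m$ is even, taking residues gives $m(K_F+\Delta)\sim0$. Let $\omega_F$ be a generator. As a rational section of $m(K_{S/C'}+B_S)$, it has a vertical and numerically trivial divisor $\sum d_cS_c$. Near $c$, the sub-pair
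$$\bigl(S,\ B_S+(1-d_c/m)S_c\bigr)$$
is crepant to $(F\times C',\Delta\times C'+F\times\{c\})$. So it is sub-lc and has an lc place over $c$. The same is true of $(S,B_S+S_c)$, and hence $d_c=0$.

Let $\omega$ be the generator of $m(K_{X'/C'}+B')$ on the generic fiber whose residue is $\omega_F$. Its divisor is pulled back from $C'$ and restricts to zero on $S$. So $\omega$ trivializes $m(K_{X'/C'}+B')$.

\smallskip\noindent\textbf{Step 3}. We bound the Galois action on $\omega$.

For $\sigma\in\operatorname{Gal}(C'/C)$ we have $\sigma^*\omega=\chi(\sigma)\omega$ for a root of unity $\chi(\sigma)$. The geometric generic fiber of $(X'',B'')$ and its $\sigma$-conjugate are crepant birational dlt Calabi-Yau pairs. Minimal lc centers of such pairs are related by birational maps compatible with residues of even degree; see \cite[Theorem 4.45]{Kol13} and \cite[Section 4]{Fuj00}.

Since $(F,\Delta,\omega_F)$ is defined over $\Cc$, both $S$ and its conjugate give $F_{\overline{K'}}$. The residues of $\omega$ on the first and of $\sigma^*\omega$ on the second are both $\omega_F$. We thus obtain a birational self-map of $F_{\overline{K'}}$ which multiplies $\omega_F$ by $\chi(\sigma)^{\pm1}$.

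As $\overline{K'}\cong\Cc$, Lemma \ref{lem: brep} gives $\chi(\sigma)^e=1$ with $e=e(a,m)$. So $\omega^e$ descends to $X$, and $emL\sim0$.
\end{proof}

\section{Models of the space of leaves}\label{sec: leaves}

\begin{defn}
Let $\Gg$ be an algebraically integrable foliation on $X$. A normal projective model $Z_0$ of its space of leaves is \emph{admissible for $X$} if every prime divisor on $Z_0$ is dominated by a prime divisor on $X$.
\end{defn}

We need four known results. In each of them $X$ is projective and $\Qq$-factorial klt, and $\Gg$ is an lc algebraically integrable foliation on $X$.

\begin{enumerate}[label=(\Alph*)]
\item Given finitely many exceptional divisors $E$ with $a(E,\Gg)<0$, there is a $\Qq$-factorial klt model of $X$ which extracts exactly these divisors. This is \cite[Theorem 2.2.3]{CHL+25} applied to the klt adjoint structure $tK_\Gg+(1-t)K_X$ with $t<1$ close to $1$. The model is klt by \cite[Proposition 3.3]{CHL+24}.
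\item If $K_\Gg$ is not pseudo-effective, then some $K_\Gg$-MMP ends with a Mori fiber space whose total space is $\Qq$-factorial klt \cite[Theorems 1.3 and 1.4]{LMX24}.
\item Let $(X,\Gg,B,\Mm)$ be an lc gfq. Let $\pi\colon X\to X_1$ be a contraction with $\Gg=\pi^{-1}\Gg_1$ and $K_\Gg+B+\Mm_X\sim_{\Rr,X_1}0$. Then this divisor is $\Rr$-linearly equivalent to the pullback of the log canonical divisor of an lc gfq $(X_1,\Gg_1,B_1,\Mm_1)$. This is the canonical bundle formula of \cite[Section 2]{CHLX23}, which extends \cite[Theorem 1.3]{LLM23}.
\item If $\Gg$ is canonical and $K_\Gg\equiv0$, then there is a quasi-\'etale cover $Y\times Z'\to X$ on which $\Gg$ is induced by the projection to $Z'$ \cite[Theorem 1.5]{Dru21}.
\end{enumerate}

\begin{prop}\label{prop: admissible}
Let $(X,\Gg,B,\Mm)$ be a projective lc gfq such that $X$ is $\Qq$-factorial klt, $\Gg$ is algebraically integrable, and $K_\Gg+B+\Mm_X\equiv0$. Then the space of leaves of $\Gg$ has a model which is admissible for $X$.
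\end{prop}
\begin{proof}
We argue by induction on $\rk\Gg$. If $\Gg=0$, take $Z_0=X$. Since $X$ is $\Qq$-factorial, $a(E,\Gg)\geq a(E,\Gg,B,\Mm)$ for every $E$, so $\Gg$ is lc.

\smallskip\noindent\textbf{Step 1}. We may assume that either $B\neq0$ or $\Gg$ is canonical, and that
\begin{equation}\label{eq: genklt}
a(E,\Gg)>-1\quad\text{for every horizontal divisor $E$ over $X$.}
\end{equation}

To see this, take an equidimensional model $W$. If $\Gg$ is not canonical, choose $W$ to contain a divisor of negative discrepancy. Let $\mathcal S$ be the set of exceptional divisors on $W$ with $a(E,\Gg)<0$. They are horizontal because $\Gg$ is lc. Let $h\colon X'\to X$ extract exactly $\mathcal S$, as in (A), and put $\Gg'=h^{-1}\Gg$.

Let $E$ be horizontal with $a(E,\Gg)=-1$. The variety $W$ is klt, and $K_{\Gg_W}=K_W$ over the generic point of $Z$. So the center of $E$ on $W$ lies in a member of $\mathcal S$. Its center on $X'$ then lies in the exceptional locus of $h$. Since $X$ is $\Qq$-factorial, this locus is the support of the effective divisor $h^*K_\Gg-K_{\Gg'}$. Thus $a(E,\Gg')>-1$. Other discrepancies do not decrease, so \eqref{eq: genklt} holds on $X'$.

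We replace the gfq by its crepant pullback, whose boundary contains every member of $\mathcal S$. Since only horizontal divisors were extracted, admissibility is unchanged.

\smallskip\noindent\textbf{Step 2}. Suppose that $K_\Gg$ is pseudo-effective.

Then $B=0$ and $K_\Gg\equiv0$, so $\Gg$ is canonical. Let $\nu\colon Y\times Z'\to X$ be as in (D). The cycles $\nu_*[Y\times\{z\}]$ define a finite morphism from $Z'$ to the Chow variety of $X$. The normalization $Z_0$ of its image is a model of the space of leaves. Every prime divisor $P\subset Z_0$ is the image of a prime divisor $P'\subset Z'$, and $\nu(Y\times P')$ dominates $P$. So $Z_0$ is admissible.

\smallskip\noindent\textbf{Step 3}. Suppose that $K_\Gg$ is not pseudo-effective.

The MMP in (B) is crepant for the gfq, preserves \eqref{eq: genklt}, and extracts no divisors. So we may assume that there is a $K_\Gg$-Mori fiber space $\pi\colon X\to X_1$. We claim that $X\dashrightarrow Z$ contracts its general fiber.

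Suppose not. Take an equidimensional model $g\colon W\to X$, $p\colon W\to Z$, and a general very ample divisor $H$ on $Z$. Then $H_X:=g_*p^*H$ is $\pi$-ample. Choose an ample divisor $A_1$ on $X_1$ such that $A:=\pi^*A_1-K_\Gg$ is ample. Let $\Delta$ be the sum of the horizontal exceptional divisors on $W$. On a general fiber $Y$ of $p$ we have
$$K_Y+\Delta|_Y+g^*A|_Y\equiv g^*\pi^*A_1|_Y+D_Y.$$
By \eqref{eq: genklt}, $D_Y\geq0$ has the same support as $\Delta|_Y$.

The class $g^*H_X|_Y$ is represented by a divisor supported on $\Delta|_Y$, and $\pi^*A_1+\delta H_X$ is ample for small $\delta>0$. Hence the displayed class is big. Apply Theorem \ref{thm: psef} to $\Delta+\Theta$, where $\Theta\sim_\Qq(1-\varepsilon)g^*A$ is general and $\varepsilon>0$ is small. It shows that $K_\Gg+(1-\varepsilon)A$ is pseudo-effective. But this class is negative on the fibers of $\pi$. The claim follows.

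Thus $\Gg=\pi^{-1}\Gg_1$, where $\Gg_1$ has smaller rank and the same space of leaves. On a general fiber of $\pi$ the divisors $K_X$ and $K_\Gg$ agree. So $\pi$ is a $K_X$-Mori fiber space. Therefore $X_1$ is $\Qq$-factorial klt and $K_\Gg+B+\Mm_X\sim_{\Rr,X_1}0$. By (C) and induction, there is a model which is admissible for $X_1$. It is also admissible for $X$.
\end{proof}

\begin{cor}\label{cor: model}
In Set-up \ref{setup}, we can choose the equidimensional model and a birational morphism $\mu\colon Z\to Z_1$ such that $Z_1$ is projective and $\Qq$-factorial klt, and $\Tt_1:=\mu_*\Tt$ satisfies $K_{\Tt_1}\equiv0$. Moreover, if $IK_{\Tt_1}\sim0$, then $IK_\Ff\sim IK_\Gg$.
\end{cor}
\begin{proof}
By Propositions \ref{prop: split}(1) and \ref{prop: admissible}, there is a model $Z_0$ which is admissible for $X$. Let $Z_1\to Z_0$ be given by Lemma \ref{lem: klt model}, and choose $Z$ to dominate $Z_1$. Let $N$ be as in Proposition \ref{prop: split}(2).

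Since $p^*N$ is exceptional over $X$ and $Z_0$ is admissible, $N$ is exceptional over $Z_0$. We have $K_{\Tt_1}\equiv\mu_*N$. Lemma \ref{lem: klt model}, applied with $D=\mu_*N+E^{\Tt_1}$, gives $\mu_*N=0$.

The exceptional divisors $K_\Tt-\mu^*K_{\Tt_1}$ and $N$ are numerically equivalent, hence equal. If $IK_{\Tt_1}\sim0$, then $IK_\Tt\sim IN$, so $Ig_*p^*K_\Tt\sim0$. We conclude by Proposition \ref{prop: split}(3).
\end{proof}

\section{Flatness of purely transcendental foliations}\label{sec: flat}

\begin{lem}\label{lem: jets}
Let $\Tt$ be a foliation of rank $r$ on a normal projective variety $Z$, and let $A$ be very ample. Let $x$ be a smooth point at which $\Tt$ is regular, and let $L$ be the germ of the leaf through $x$. Assume that no algebraic curve through $x$ is tangent to $\Tt$. Then for every positive integer $t$ and all $k\gg0$, the map
$$H^0(Z,kA)\to\Oo_{L,x}/\mathfrak m_x^{tk}$$
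is surjective.
\end{lem}
\begin{proof}
Let $U\ni x$ be an affine chart of the embedding given by $A$. Let $R_k\subset\Oo(U)$ be the space of restrictions of polynomials of degree at most $k$. For $u\in\Oo(U)$, write $\ord u$ for the order of $u|_L$ at $x$. Fix finitely many vector fields $\partial_i$ generating $\Tt|_U$. There is a constant $c$ such that $\partial_iR_k\subset R_{k+c}$ for all $i$ and $k$.

Let $\mathcal B\subset U$ be the common zero set of all $u\in R_k$ with $\ord u\geq2tk$, for all $k$. We claim that $x$ is an isolated point of $\mathcal B$.

Suppose that $\mathcal B$ contains an irreducible curve $V\ni x$. Put $T=2t(c+1)+1$, and let $u\in R_k$ have $\ord u\geq Tk$. A derivative of $u$ of order at most $k$ in the $\partial_i$ lies in $R_{(c+1)k}$ and has order at least $2t(c+1)k$. So all these derivatives vanish on $V$.

At a general point $y\in V$, the curve is not tangent to $\Tt$. The leaves through the points of $V$ near $y$ therefore sweep out a smooth germ $\Sigma$ of dimension $r+1$, and $u|_\Sigma\in\mathfrak m_y^{k+1}$. Thus the surjection $R_k\to\Oo_{\Sigma,y}/\mathfrak m_y^{k+1}$ kills a subspace of codimension at most $\dim\Oo_{L,x}/\mathfrak m_x^{Tk}=O(k^r)$. Its target has dimension $\binom{k+r+1}{r+1}$. This is impossible for $k\gg0$, and the claim follows.

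Taking powers, we find $k_0$ and finitely many $u_i\in R_{k_0}$ with $\ord u_i\geq2tk_0$ which generate an $\mathfrak m_x$-primary ideal $J\subset\Oo_{Z,x}$. Choose $k_1$ such that $R_{k_1}$ surjects onto $\Oo_{Z,x}/J$. The space $J^j/J^{j+1}$ is spanned by products of $R_{k_1}$ with monomials of degree $j$ in the $u_i$. Hence $R_{jk_0+k_1}$ surjects onto $\Oo_{Z,x}/J^{j+1}$, and so onto $\Oo_{L,x}/\mathfrak m_x^{2t(j+1)k_0}$. The lemma follows.
\end{proof}

\begin{lem}\label{lem: nef}
Let $S$ be a normal projective surface and $A$ an ample Cartier divisor. Let $\Ee$ be an $A$-semistable vector bundle of rank $r$ with $c_1(\Ee)\equiv0$, and put $\rho_j=\rk\Sym^j\Ee$. Assume that for every $\eta>0$, every positive integer $t$, and all $l\gg0$,
\begin{equation}\label{eq: many}
\sum_{j<tl}h^0\bigl(\Sym^j\Ee\otimes\Oo(lA)\bigr)\geq(1-\eta)\frac{l^2A^2}{2}\sum_{j<tl}\rho_j.
\end{equation}
Then $\Ee$ is nef.
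\end{lem}
\begin{proof}
Replacing $A$ by a multiple, we may assume that $A$ is very ample and that $\Ee$ is semistable on a general curve $C\in|A|$ (Mehta-Ramanathan). All Schur powers of $\Ee|_C$ are then semistable of degree zero.

\smallskip\noindent\textbf{Step 1}. We show that some symmetric power is almost generated after a small twist.

For given $l$, let $\mathcal W_j\subset\Sym^j\Ee$ be the saturated subsheaf such that $\mathcal W_j(lA)$ is generically generated by $H^0(\Sym^j\Ee\otimes\Oo(lA))$. Every subsheaf of $\mathcal W_j|_C$ has non-positive degree. Restricting successively to $C$, we get
$$h^0\bigl(\Sym^j\Ee\otimes\Oo(lA)\bigr)=h^0(\mathcal W_j(lA))\leq\rk\mathcal W_j\cdot\sum_{i=0}^l(iA^2+1).$$
So \eqref{eq: many} gives $\sum_{j<tl}\rk\mathcal W_j\geq(1-2\eta)\sum_{j<tl}\rho_j$ for $l\gg0$. If $t$ is large, the terms with $j<l/\eta$ contribute less than $\eta\sum_{j<tl}\rho_j$. Hence for every $\eta>0$ there are arbitrarily large $j$ and $l$ with
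\begin{equation}\label{eq: rank}
l\leq\eta j\qquad\text{and}\qquad\rho:=\rk\mathcal W_j\geq(1-3\eta)\rho_j.
\end{equation}

\smallskip\noindent\textbf{Step 2}. Suppose that $\Ee$ is not nef. We show that sections must vanish to high order.

Let $P$ be the projectivization of the pullback of $\Ee$ to a resolution of $S$, with tautological class $\xi$. There is a curve $\sigma\subset P$ with $\xi\cdot\sigma<0$, and its image in $S$ is a curve. Choose an ample divisor $H$ such that $T_P(H)$ is globally generated. If a nonzero section of $j\xi+lA$ has multiplicity $\mu$ along $\sigma$, its leading term shows that $(j\xi+lA+\mu H)\cdot\sigma\geq0$. So there is $0<\delta\leq1$ such that $\mu\geq\delta j$ whenever $l\leq\eta j$ and $\eta$ is small.

Let $x$ be a point where a general $C$ meets the image of $\sigma$. By openness, $\Ee$ is semistable on a general member of $|A|$ through $x$. Choose a frame $e_1,\dots,e_r$ of $\Ee$ near $x$ such that $e_2,\dots,e_r$ vanish at a point of $\sigma$ over $x$. Every section $\sum s_\beta e^\beta$ of $\Sym^j\Ee\otimes\Oo(lA)$ then satisfies
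$$\ord_xs_\beta\geq\delta j/2\qquad\text{whenever}\qquad\beta_2+\dots+\beta_r\leq\delta j/2.$$
There are at least $\delta'\rho_j$ such multi-indices $\beta$, where $\delta'>0$ does not depend on $j$ or $\eta$.

\smallskip\noindent\textbf{Step 3}. Take $j,l$ as in \eqref{eq: rank}, and take $\rho$ generically independent sections. Their wedge product is a nonzero section of $\bigwedge^\rho\Sym^j\Ee\otimes\Oo(\rho lA)$. Each of its minors uses at least $(\delta'-3\eta)\rho_j$ of the above multi-indices. So it vanishes at $x$ to order at least $(\delta'-3\eta)\rho_j\delta j/2$.

On the other hand, restrict it to a general member of $|A|$ through $x$. Semistability bounds its order at $x$ by $\rho lA^2\leq\eta j\rho_jA^2$. For small $\eta$ this is a contradiction.
\end{proof}

\begin{thm}\label{thm: flat}
Let $\Tt$ be a purely transcendental foliation with $K_\Tt\equiv0$ on a projective $\Qq$-factorial klt variety $Z$. Then there is a quasi-\'etale Galois cover $Z'\to Z$ on which the reflexive pullback of $\Tt$ is locally free and numerically flat.
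\end{thm}
\begin{proof}
We may assume that $\Tt\neq0$, so that $n=\dim Z\geq2$. By Lemma \ref{lem: semistable}, $\Tt$ is semistable for every polarization. Let $A$ be sufficiently ample, and let $S_0$ be a very general complete intersection surface of members of $|A|$. It has quotient singularities. There is a finite cover $\pi\colon S\to S_0$, with $S$ normal, such that the reflexive pullback $\Ee$ of $\Tt^*|_{S_0}$ is locally free and $c_2(\Ee)$ computes the orbifold Chern number $\hat c_2(\Tt)\cdot A^{n-2}$ up to the factor $\deg\pi$; see \cite{LT18}. The bundle $\Ee$ is semistable for the pullback of $A$, which we again denote by $A$.

We verify \eqref{eq: many}. Let $Z^\circ$ be the locus where $Z$ is smooth and $\Tt$ is regular. Then $S^\circ=\pi^{-1}(Z^\circ)$ has finite complement in $S$. Given $\eta\in(0,1)$, $t$, and $l$, put $k=\lfloor\eta l/4\rfloor$. Let $\mathcal J$ be the pullback to $S^\circ$ of the bundle of jets of order less than $tl$ of sections of $\Oo(kA)$ along the leaves. It has a filtration with quotients $\Sym^j\Ee\otimes\Oo(kA)$ for $j<tl$.

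Apply Lemma \ref{lem: jets} at a very general point of $S_0$. It shows that $\mathcal J$ is generically generated by global sections for $l\gg0$. Hence
$$\sum_{j<tl}h^0\bigl(S,\Sym^j\Ee\otimes\Oo(lA)\bigr)\geq h^0\bigl(S^\circ,\mathcal J((l-k)A)\bigr)\geq h^0(S,(l-k)A)\sum_{j<tl}\rho_j.$$
This gives \eqref{eq: many}.

By Lemma \ref{lem: nef}, $\Ee$ is numerically flat, so $\hat c_2(\Tt)\cdot A^{n-2}=0$. A semistable reflexive sheaf on a projective klt variety with $c_1\equiv0$ and $\hat c_2\cdot A^{n-2}=0$ becomes locally free and numerically flat on a quasi-\'etale Galois cover; see \cite[Theorem 1.4]{LT18} and \cite[Theorem 4.1]{Gac20}. The theorem follows.
\end{proof}

\section{Index theorem for numerically flat foliations}\label{sec: index flat}

\begin{lem}\label{lem: det}
Let $V$ be a representation of a group on a $\Qq$-vector space of dimension at most $2n$. Let $U$ be an irreducible constituent of $V_\Cc$. If $\det U$ has finite order $m$, then $m$ divides $I_n$.
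\end{lem}
\begin{proof}
The group $\operatorname{Aut}(\Cc)$ permutes the isomorphism classes of the constituents, of which there are at most $2n$. The orbit of $\det U$ has $\varphi(m)$ elements. So $\varphi(m)\leq2n$.
\end{proof}

\begin{lem}\label{lem: general type}
Let $Y$ be a smooth projective variety. Let $\Ee\to T_Y$ be a morphism from a numerically flat bundle whose image is generically a foliation with a Zariski dense leaf. Then $Y$ has no dominant rational map to a positive-dimensional variety of general type.
\end{lem}
\begin{proof}
Let $\psi\colon Y\dashrightarrow V$ be such a map, with $V$ smooth of dimension $m$. It is defined outside a subset of codimension $2$, which we discard. Because of the dense leaf, the map $\psi^*\Omega_V\to\Ee^*$ is nonzero. So its kernel $\mathcal K$ has rank $s<m$. Its image is a subsheaf of $\Ee^*$, so $c_1(\mathcal K)-\psi^*K_V$ is pseudo-effective.

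Let $Y_0\subset Y$ be a very general complete intersection of dimension $m$. It is generically finite over $V$. Hence $\det\mathcal K|_{Y_0}$ is big and embeds in $\Omega^s_{Y_0}$. This contradicts Bogomolov's theorem that a line bundle in $\Omega^s_{Y_0}$ has Iitaka dimension at most $s$.
\end{proof}

\begin{thm}\label{thm: index flat}
Let $W$ be a smooth projective variety, and let $\Ee\subset T_W$ be a purely transcendental foliation which is a numerically flat vector bundle. Assume that the Zariski closure of a very general leaf has dimension at most $n$. Then $(\det\Ee)^{\otimes I_n}\cong\Oo_W$.
\end{thm}
\begin{proof}
We argue by induction on $\rk\Ee$, the case $\Ee=0$ being trivial. We denote all pullbacks of $\Ee$ again by $\Ee$.

By \cite{Bon06} there is a dominant map $q\colon W\dashrightarrow S$ which is constant on the leaves, such that a very general leaf is Zariski dense in its fiber. Local sections of $\Ee$ lift to the graph of $q$ and to its functorial resolution. By Lemma \ref{lem: saturated}, we may therefore assume that $q$ is a morphism.

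Let $\tau$ be the unitary representation of $\pi_1(W)$ given by the graded pieces of $\Ee$. Choose a finite \'etale Galois cover $W_1\to W$ such that $\tau(\pi_1(W_1))$ is neat \cite[Theorem 6.11]{Rag72}. Every subgroup of this group is torsion free and has connected Zariski closure. Let $q_1\colon W_1\to S_1$ be the Stein factorization, and let $Y$ be a very general fiber. Then $\dim Y\leq n$, and $\Ee|_Y$ has a Zariski dense leaf.

\medskip\noindent\textbf{Case 1}. $h^1(Y,\Oo_Y)>0$.

The image of $\Ee|_Y\to\Lie\Alb(Y)\otimes\Oo_Y$ is both a quotient and a subsheaf of numerically flat bundles. So it has degree zero, and it equals $\mathfrak a\otimes\Oo_Y$ for a fixed subspace $\mathfrak a$. Let $A_0$ be the smallest abelian subvariety with $\mathfrak a\subset\Lie A_0$. The Albanese image of $Y$ is invariant under $\mathfrak a$, hence under $A_0$. The map $Y\to\Alb(Y)/A_0$ is constant on a dense leaf, so $A_0=\Alb(Y)$. It follows that $\mathfrak a\neq0$, that the Albanese map is surjective, and that $b_1(Y)\leq2n$.

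Over the locus where $q_1$ is smooth, the pullback of $R^1q_{1*}\mathbb Z$ to $W_1$ is Galois equivariant. It descends to a variation of Hodge structure $\Hh$ of weight one and rank at most $2n$ on a dense open subset $W^\circ\subset W$. We polarize it by the K\"ahler form $\omega$ of an ample class on $W$. Evaluation of $1$-forms gives a nonzero map
$$\theta\colon\Ee|_{W^\circ}\to(\Hh^{1,0})^*\cong\Hh^{0,1}.$$
Let $\Ee'\subsetneq\Ee$ be the saturated subsheaf extending $\ker\theta$, and put $\mathcal Q=\Ee/\Ee'$.

We claim that $\theta$ is uniformly bounded, for the Hodge metric on the target and a fixed smooth metric on $\Ee$. Cover $W_1$ by finitely many coordinate balls with frames of $\Ee$, such that the concentric balls of half the radius still cover. Let $w$ lie on a smooth fiber $Y_w$ of dimension $k$, and let $\alpha\in H^0(Y_w,\Omega^1)$ and $v\in\Ee_w$. Extend $v$ with constant coefficients in the frame. Then $\alpha(v)$ is a holomorphic function on the part of $Y_w$ in the ball. Lelong's mean value inequality on analytic sets gives
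$$|\alpha(v)(w)|^2\leq C|v|^2\int_{Y_w}|\alpha|_\omega^2\,\omega^k,$$
with $C$ independent of $w$. The integral is a fixed multiple of the squared Hodge norm of $\alpha$. This proves the claim.

The bundle $\Hh^{0,1}$ has semi-negative curvature. So the Hodge metric induces a semi-negative metric on $\det\mathcal Q$ over a dense open set. By the claim, it extends to a semi-negative singular metric on $W$. But $c_1(\mathcal Q)=-c_1(\Ee')$ is pseudo-effective. Hence the curvature current vanishes. This has two consequences.

First, $c_1(\Ee')\equiv0$, so $\Ee'$ is a numerically flat subbundle. It is a foliation, because on the fibers it is cut out in $\Ee$ by closed forms. By induction, $(\det\Ee')^{\otimes I_n}$ is trivial.

Second, by Griffiths' curvature formula, both the second fundamental form of $\mathcal Q\subset\Hh^{0,1}$ and the adjoint of the Higgs field vanish on $\mathcal Q$. So, after shrinking $W^\circ$, the bundle $\mathcal Q$ comes from a unitary sub-local system of $\Hh_\Cc$. The determinant of every sub-local system of $\Hh_\Cc$ has finite order \cite[4.2.8]{Del71}. By Lemma \ref{lem: det}, the monodromy on $W^\circ$ of the flat line bundle $\det\mathcal Q$ has order dividing $I_n$. Since $\pi_1(W^\circ)\to\pi_1(W)$ is surjective, $(\det\mathcal Q)^{\otimes I_n}$ is trivial. This settles Case 1.

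\medskip\noindent\textbf{Case 2}. $h^1(Y,\Oo_Y)=0$.

The Zariski closure of $\tau(\pi_1(Y))$ is connected and reductive. Since $b_1(Y)=0$, it is semisimple. If it were nontrivial, a finite \'etale cover of $Y$ would dominate a positive-dimensional variety of general type, namely its Shafarevich variety \cite{Zuo96,CCE15}. This contradicts Lemma \ref{lem: general type}. So $\Ee|_Y$ is an iterated extension of trivial bundles. As $h^1(\Oo_Y)=0$, it is trivial.

Thus $\mathfrak f:=H^0(Y,\Ee)$ is a Lie algebra of vector fields on $Y$. The group $\operatorname{Aut}^0(Y)$ is linear. Let $\mathbf G$ be its smallest algebraic subgroup with $\mathfrak f\subset\Lie\mathbf G$. It is connected and has a dense orbit.

Since $\Ee$ is purely transcendental, $\mathfrak f$ does not contain the Lie algebra of any positive-dimensional algebraic subgroup. By Chevalley's theorem, $[\mathfrak f,\mathfrak f]$ is the Lie algebra of $[\mathbf G,\mathbf G]$ \cite[7.9]{Bor91}. So $\mathbf G$ is commutative, say $\mathbf G=\mathbf T\times\mathbf V$ with $\mathbf T$ a torus and $\mathbf V$ a vector group. Every subspace of $\Lie\mathbf V$ is algebraic, so $\mathfrak f$ injects into $\Lie\mathbf T$.

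For a nonzero rational function $u$, write $\lambda(u)=(du/u)|_\Ee$. The dense orbit is isomorphic to $\mathbf G$. So the characters of $\mathbf T$ give rational functions $u$ on $Y$ for which the $\lambda(u)$ are global sections spanning $H^0(Y,\Ee^*)$.

Since $Y$ is very general, such functions exist on the generic fiber after a generically finite base change $S'\to S_1$, with $S'$ projective. Let $W'$ be the normalization of the main component of $W_1\times_{S_1}S'$. Local sections of $\Ee$ lift to derivations on $W'$ which kill the functions from $S'$. Every vertical prime divisor on $W'$ is locally a component of the zero set of such a function, so it is invariant. Hence the $\lambda(u)$ have no vertical poles. They are therefore global sections of $\Ee^*$ on $W'$.

Let $K$ be a finite Galois extension of $\Cc(W)$ containing $\Cc(W')$. Let $\widetilde W$ be an equivariant resolution of the normalization of $W$ in $K$. Let $\Lambda\subset H^0(\widetilde W,\Ee^*)$ be the $\Qq$-span of those $\lambda(u)$, with $u\in K^*$, which are global sections. It is Galois invariant and generically generates $\Ee^*$. Nonzero sections have no zeros, so $\Ee$ is trivial on $\widetilde W$ and $\Lambda_\Cc\to H^0(\widetilde W,\Ee^*)$ is surjective.

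We claim that $\dim_\Qq\Lambda\leq n$. Suppose that $\lambda(u_1),\dots,\lambda(u_s)\in\Lambda$ are $\Qq$-linearly independent. A very general element of $H^0(\widetilde W,\Ee)$ is a $\Cc(S)$-linear derivation of $K$. The monomials in the $u_i$ are eigenvectors for it, with pairwise distinct eigenvalues in $\Cc$. So the $u_i$ are algebraically independent over $\Cc(S)$, and $s\leq n$.

By Lemma \ref{lem: det}, the Galois group acts on $H^0(\widetilde W,\det\Ee^*)$ through a character of order dividing $I_n$. The $I_n$-th power of a generator descends to a nowhere vanishing section on $W$. This settles Case 2.
\end{proof}

\begin{cor}\label{cor: index}
Let $\Tt$ be a purely transcendental foliation with $K_\Tt\equiv0$ on a projective $\Qq$-factorial klt variety $Z$ of dimension $n$. Then $I_nK_\Tt\sim0$.
\end{cor}
\begin{proof}
Let $Z'\to Z$ be the cover of Theorem \ref{thm: flat}, with Galois group $G$. Let $W\to Z'$ be the functorial resolution. The pullback $\Ee$ to $W$ of the numerically flat bundle on $Z'$ maps to $T_W$. By Lemma \ref{lem: saturated}, it is the induced foliation.

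Choose a smooth projective curve $C$ with a free $G$-action. Regard $\Ee$ as a foliation on $W\times C$ tangent to the first factor. It descends to $(W\times C)/G$, where it satisfies the hypotheses of Theorem \ref{thm: index flat}. So $(\det\Ee)^{\otimes I_n}$ has a $G$-invariant trivialization on $W\times C$. This trivialization is constant along $C$, so it comes from one on $W$. Since $Z'\to Z$ is quasi-\'etale, it descends to $Z$ outside codimension $2$.
\end{proof}

\section{Proofs of the main theorems}\label{sec: proof}

\begin{proof}[Proof of Theorem \ref{thm: precise}(2)]
Linear equivalence is preserved by birational pushforward. So, by Corollary \ref{cor: klt model}, we may add $1$ to $\Gamma$ and assume that we are in Set-up \ref{setup}. By Theorem \ref{thm: precise}(1), the coefficients of $B$ lie in a finite set depending only on $d$ and $\Gamma$.

By Propositions \ref{prop: split}(1) and \ref{prop: algebraic}, we have $I'(K_\Gg+B)\sim0$ for some $I'=I'(d,\Gamma)$. By Corollaries \ref{cor: model} and \ref{cor: index}, we have $I_{d-a}K_\Ff\sim I_{d-a}K_\Gg$, where we put $I_0=1$. Since $I_{d-a}$ divides $I_d$, we may take $I=\operatorname{lcm}(I',I_d)$.
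\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Part (1) follows from Theorem \ref{thm: precise}(1). Part (2) follows from Theorem \ref{thm: precise}(2) and $(\Ind_d)$ \cite{Xu19,JL21,OAI26}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: transcendental}]
By Corollary \ref{cor: klt model}, we may assume that we are in Set-up \ref{setup} with $\Gg=0$. Proposition \ref{prop: split}(1) gives $B=0$, and Corollary \ref{cor: index} gives $I_dK_\Ff\sim0$.

Now let $d\geq2$. Every $m$ with $\varphi(m)\leq2$ divides $12$, and $\varphi(12)=4$. So it suffices to construct an example of index $m$ whenever $4\leq\varphi(m)\leq2d$.

Let $A$ be an abelian variety of dimension $s=\varphi(m)/2\geq2$ with complex multiplication by $\mathbb Z[\zeta_m]$. Let $\ell\subset\Lie A$ be an eigenline of $\zeta_m$; its eigenvalue is a primitive $m$-th root of unity. The smallest abelian subvariety tangent to $\ell$ is $\zeta_m$-invariant. It equals $A$, because $H_1(A,\Qq)=\Qq(\zeta_m)$ is irreducible. So $\ell$ defines a regular purely transcendental foliation of rank one on $A\times\mathbb P^{d-s}$.

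The nontrivial powers of $\zeta_m$ have isolated fixed points on $A$. Hence the quotient map to $X=(A/\langle\zeta_m\rangle)\times\mathbb P^{d-s}$ is quasi-\'etale, and the induced foliation $\Ff$ on $X$ is lc. The group acts on $\ell^*$ by a character of order $m$. So $jK_\Ff\sim0$ if and only if $m$ divides $j$.
\end{proof}

\end{document}
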